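\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
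\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Osgood couplings and the range of the comparison principle]{Osgood couplings and the exact range of the comparison principle for integro-differential Isaacs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a strict comparison principle for Hamilton--Jacobi--Isaacs equations whose linear parts can be coupled so that some function of the distance grows at most at an Osgood rate. This extends a theorem of Della Corte, Fuchs, Kraaij and Nendel, which requires linear growth of the squared distance, Isaacs' condition and compact control sets. We apply it to possibly degenerate jump kernels $a_\theta(x,z)|z|^{-q-\sigma}$, where $a_\theta$ has H\"older regularity $\gamma\in(0,\infty]$ in $x$ and is only measurable in $z$. In every dimension, comparison holds for all such equations if and only if $\sigma\le\min\{\gamma,3/2\}$ and $(\sigma,\gamma)\ne(3/2,3/2)$. Outside this range we construct equations with two bounded, uniformly continuous solutions. In particular, above the order $3/2$ no amount of smoothness in $x$ guarantees uniqueness.
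\end{abstract}

\maketitle

\section{Introduction}

We study the comparison principle for viscosity solutions of
\begin{equation}\label{eq:HJ}
f-\lambda Hf=h,\qquad \lambda>0,\ h\in C_b(\R^q),
\end{equation}
where $Hf=\sup_{\theta_1\in\Theta_1}\inf_{\theta_2\in\Theta_2}H_\theta f$ and $\theta=(\theta_1,\theta_2)$. The model case is
\begin{equation}\label{eq:model}
H_\theta f=\ip{b_\theta}{\nabla f}+\tfrac12\Tr(\Sigma_\theta\Sigma_\theta^TD^2f)+J_\theta f+\cH_\theta(\nabla f)-\cI_\theta
\end{equation}
with a jump part of order $\sigma\in(0,2)$,
\begin{equation}\label{eq:jump}
J_\theta f(x)=\int\big[f(x+z)-f(x)-\chi(z)\ip{z}{\nabla f(x)}\big]a_\theta(x,z)\,\nu(\mathrm dz),\qquad \nu(\mathrm dz)=\frac{\mathrm dz}{|z|^{q+\sigma}}.
\end{equation}
Here $a_\theta\ge0$ is bounded and may vanish. As usual, $\chi=\one_{\{|z|\le1\}}$ if $\sigma\ge1$ and $\chi=0$ if $\sigma<1$.

The theory for local equations is presented in \cite{CIL}, and the theory for jumps in L\'evy--It\^o form in \cite{BI}. Comparison for $x$-dependent L\'evy measures that integrate $|z|$ near the origin goes back to work of Soner and Sayah; see \cite{Sa} and the account in \cite{GMS}. Guillen, Mou and \'Swi\k{e}ch \cite{GMS} proved comparison when the L\'evy measure is Lipschitz in $x$ for a transport metric. This covers Lipschitz kernels of order $\sigma<1$, and they ask which further measures can be treated. Della Corte, Fuchs, Kraaij and Nendel \cite{DFKN} gave a formulation in terms of couplings of operators, which includes diffusions and yields a stronger, \emph{strict} comparison principle. Their condition amounts to at most linear growth of the squared distance under the coupling.

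For general kernels \eqref{eq:jump} with $\sigma\ge1$, the results we know of need an additional ingredient. This is either a priori regularity of a solution, as provided by ellipticity \cite{MS,GMS,CGT}, or a superlinear coercive Hamiltonian \cite{CLLT}. The general problem is recorded as open in \cite{GMS,CGT,CLLT}.

Our results, Theorems \ref{th:main} and \ref{th:range}, make three contributions.
\begin{enumerate}[(1)]
\item We prove the strict comparison principle when some function of the distance, possibly concave, grows at most at an Osgood rate under a coupling. The control sets are arbitrary, and Isaacs' condition is not needed.
\item We verify this condition for all kernels of order $\sigma<3/2$ that have H\"older regularity $\sigma$ in $x$, and for $\sigma=3/2$ under any higher regularity. No ellipticity, symmetry or regularity in $z$ is required.
\item We show that uniqueness fails for every other pair of order and regularity. The criterion in (1) is therefore exact on this scale.
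\end{enumerate}
We describe the ideas heuristically.

\smallskip
{\bfseries Concave gauges.}
If the jump rates at $x$ and $y$ differ by an amount of order $r=|x-y|$, some jumps cannot be matched. The squared distance then typically grows at rate $r$ rather than $r^2$, even for smooth kernels. We use $r^{\sigma/2}$ instead. For a concave function of the distance, it pays to couple the common jumps so that the distance fluctuates. This is the principle behind reflection coupling \cite{LR} and the Ishii--Lions method \cite{IL}; see \cite{BCI,PR} for nonlocal versions. The treatment of Osgood rates follows the classical idea of Yamada and Watanabe \cite{YW}.

\smallskip
{\bfseries The order $3/2$.}
Suppose that $a$ is of size one on a fraction $\varrho$ of the shell $|z|\approx s>r$ and vanishes on the rest. Unmatched jumps increase $r^{\sigma/2}$ at the relative rate $\varrho s^{1-\sigma}$. Since $a$ is bounded, the common jumps cannot be too concentrated, and they can be coupled to decrease $r^{\sigma/2}$ at the relative rate $\varrho^3s^{-\sigma}$. The difference is largest for $\varrho\approx s^{1/2}$, where it is of order $s^{3/2-\sigma}$. Thus the jumps that cause the loss also supply enough ellipticity to control it, up to order $3/2$.

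\smallskip
{\bfseries Resonant jumps.}
On a function of period $\ell$, jumps of size close to $\ell$ have almost no effect, but their compensator acts as a large drift. For $\sigma>3/2$, smooth kernels produce in this way drifts with arbitrarily large Lipschitz constants. These drive the counterexample.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} fixes the setting, and Section \ref{sec:main} states the results. Section \ref{sec:appl} verifies the coupling condition for \eqref{eq:model}. Test functions are constructed in Section \ref{sec:test} and used in Section \ref{sec:proof} to prove Theorem \ref{th:main}. Section \ref{sec:counter} contains the counterexamples.

\section{Preliminaries and general setting}\label{sec:prelim}

\subsection{Notation}
Let $E=\R^q$ and $d(x,y)=|x-y|$, and let $\|\cdot\|$ be the supremum norm. Following \cite{DFKN}, $C_c^\infty$ denotes the smooth functions on $E$ that are \emph{constant} outside a compact set. We put $(f\oplus g)(x,y)=f(x)+g(y)$ and $f\ominus g=f\oplus(-g)$. A \emph{modulus} is a nondecreasing function $\varpi\ge0$ with $\varpi(0+)=0$. A maximum or minimum is \emph{strong} if it is global and every optimizing sequence converges to the optimizer. We write $s\asymp t$ if $s/t$ lies between positive constants.

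For $\gamma=n+\alpha$ with $n\in\{0,1,\dots\}$ and $\alpha\in(0,1]$, let $\cC^\gamma=C_b^{n,\alpha}(E)$. In particular, $\cC^1$ consists of the bounded Lipschitz functions. A family of Borel functions $a_\theta:E\times\R^q\to[0,\infty)$ is of \emph{class $\cK_\gamma$} if
\[
\sup_{\theta,z}\|a_\theta(\cdot,z)\|_{\cC^\gamma}<\infty .
\]
It is of class $\cK_\infty$ if this holds for all finite $\gamma$. The classes decrease as $\gamma$ increases.

\subsection{Viscosity solutions}
Fix a nonnegative $V\in C^1(E)$ with compact sublevel sets, and let $\cD=C_c^\infty+\R V$.

\begin{definition}\label{def:visc}
A bounded upper semicontinuous $u$ is a \emph{subsolution} of \eqref{eq:HJ} if $u(x)-\lambda Hf(x)\le h(x)$ whenever $f\in\cD$ and $u-f$ has a strong maximum at $x$. \emph{Supersolutions} are defined symmetrically, and a \emph{solution} is both.
\end{definition}

For \eqref{eq:model} we take $V(x)=\log(1+|x|^2/2)$. A subsolution in the usual sense, with test functions in $C_b^2$, then satisfies Definition \ref{def:visc}. Indeed, we may replace $V$ by a minorant in $C_c^\infty$ that equals $V$ on a large sublevel set and is large outside it. This preserves the maximum and does not increase $Hf(x)$. The same applies to supersolutions. Our counterexamples are solutions in both senses.

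\subsection{Couplings and Osgood growth}
Let $A$ be a linear map from $\cD$ to the real functions on $E$. It satisfies the \emph{maximum principle} if $Af(x)\le0$ whenever $f\in C_c^\infty$ attains its maximum at $x$. For $\Phi\in C^2(E^2)$, set
\[
\Gamma_A\Phi(x,y)=\sup\big\{Af(x)-Ag(y)\;\big|\;f,g\in C_c^\infty,\ f\ominus g-\Phi\text{ attains its maximum at }(x,y)\big\}.
\]
Suppose that $\widehat A$ is a coupling as in \cite{DFKN}: a linear operator on $E^2$ that satisfies the maximum principle and $\widehat A(f\oplus g)=Af\oplus Ag$. Then $\Gamma_A\Phi\le\widehat A\Phi$ for $\Phi$ in its domain. So $\Gamma_A$ is bounded by every coupling, and one may use a different coupling at each pair of points. Clearly $\Gamma_{A+A'}\le\Gamma_A+\Gamma_{A'}$.

\begin{lemma}\label{lem:chain}
Let $A$ satisfy the maximum principle and let $\Upsilon$ be smooth, concave and nondecreasing. If $\Gamma_A\Phi(x,y)\le c$, then $\Gamma_A(\Upsilon\circ\Phi)(x,y)\le\Upsilon'(\Phi(x,y))\,c$.
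\end{lemma}

\begin{proof}
Put $s=\Upsilon'(\Phi(x,y))$. If $f\ominus g-\Upsilon\circ\Phi$ is maximal at $(x,y)$, then so is $f\ominus g-s\Phi$, because $\Upsilon$ lies below its tangent. Divide by $s$ if $s>0$, and use the maximum principle if $s=0$.
\end{proof}

\begin{definition}\label{def:osgood}
A \emph{gauge} is a sequence of nondecreasing functions $\rho_n:[0,\infty)\to[0,\infty)$ with $\rho_n\circ d$ smooth, such that
\[
\rho_n(0)\to0,\qquad\liminf_n\rho_n(r)>0\ \text{ for }r>0,\qquad r\rho_n'(r)\le C\rho_n(r)\ \text{ for all }n,r.
\]
An \emph{Osgood function} is a nondecreasing $\omega:[0,\infty)\to[0,\infty)$ with $\omega(t)\ge t$ and $\int_0^1\mathrm dt/\omega(t)=\infty$.

A family $\{A_\theta\}$ has \emph{Osgood growth} if for every compact $K\subseteq E$ there are a gauge, an Osgood function, $r_0>0$ and $e_n\downarrow0$ such that
\[
\Gamma_{A_\theta}(\rho_n\circ d)(x,y)\le\omega\big(\rho_n(|x-y|)\big)+e_n
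\]
for all $n$ and $\theta$, and all $x,y\in K$ with $|x-y|\le r_0$.
\end{definition}

\section{Assumptions and main results}\label{sec:main}

\begin{theorem}[Strict comparison principle]\label{th:main}
Let $\Theta_1,\Theta_2$ be arbitrary nonempty sets, and let
\[
Hf=\sup_{\theta_1\in\Theta_1}\inf_{\theta_2\in\Theta_2}H_\theta f,\qquad H_\theta f(x)=A_\theta f(x)+\cB_\theta(x,\nabla f(x))-\cI_\theta(x),
\]
with $\cI_\theta:E\to(-\infty,\infty]$. Suppose that Assumption \ref{as:reg} below holds and that:
\begin{enumerate}[(a)]
\item The family $\{A_\theta\}$ has Osgood growth.
\item Each $\cB_\theta(x,\cdot)$ is convex. For every compact $K$ there is a modulus $\varpi_K$ such that, for all $\theta$, all $x,y\in K$ and all $\alpha>1$,
\begin{gather*}
\cB_\theta(x,\alpha(x-y))-\cB_\theta(y,\alpha(x-y))\le\varpi_K(\alpha|x-y|^2+|x-y|),\\
\cI_\theta(y)\le\cI_\theta(x)+\varpi_K(|x-y|).
\end{gather*}
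\item There is $c_V\ge0$ with $H_\theta V\le c_V$ for all $\theta$.
\end{enumerate}
Let $u$ be a subsolution of \eqref{eq:HJ} with $h=h_1$ and $v$ a supersolution with $h=h_2$. Then, for every compact $K$ and every $\eps\in(0,1)$,
\begin{equation}\label{eq:strict}
\sup_K(u-v)\le\eps C+\sup_{\widehat K}(h_1-h_2),
\end{equation}
where
\begin{align*}
\widehat K&=\big\{V\le\textstyle\sup_KV+2(\|u\|+\|v\|)/\eps\big\},\\
C&=\|u\|+\|v\|+\|h_1\|+\|h_2\|+2\textstyle\sup_KV+2\lambda c_V.
\end{align*}
In particular, $\sup(u-v)\le\sup(h_1-h_2)$.
\end{theorem}

\begin{theorem}[Exact range]\label{th:range}
Let $q\ge1$, $\sigma\in(0,2)$ and $\gamma\in(0,\infty]$. Consider the Hamiltonians \eqref{eq:model} with kernels of class $\cK_\gamma$ whose other coefficients satisfy Assumption \ref{as:coef} below.
\begin{enumerate}[(a)]
\item If
\begin{equation}\label{eq:range}
\sigma\le\min\{\gamma,3/2\}\qquad\text{and}\qquad(\sigma,\gamma)\ne(3/2,3/2),
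\end{equation}
then all of them satisfy the hypotheses of Theorem \ref{th:main}, and hence \eqref{eq:strict}.
\item If \eqref{eq:range} fails, there is one of them, with $b_\theta=0$, $\Sigma_\theta=0$ and $\cH_\theta=0$, for which $f-Hf=0$ has two distinct bounded, uniformly continuous viscosity solutions.
\end{enumerate}
\end{theorem}

Part (a) includes linear and Bellman equations, by taking singletons as control sets. For $\sigma<1$, statements of this type appear in \cite{Sa,GMS}; the main content of (a) is the range $1\le\sigma\le3/2$. The restriction $\sigma\le\gamma$ is the scaling familiar from Girsanov's example \cite{Gi}. The examples in (b) use both players and degenerate kernels. We do not decide whether the range is larger for linear or Bellman equations, and we do not address uniformly elliptic kernels outside \eqref{eq:range}.

\subsection{Regularity assumptions}

\begin{assumption}\label{as:reg}
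Each $A_\theta$ is linear on $\cD$ and satisfies the maximum principle. For every compact $K$ there is $C_K$ with $|A_\theta f(x)|\le C_K\|f\|_{C^2}$ for all $\theta$, $x\in K$ and $f\in C_c^\infty$. The functions $\cB_\theta$ are equicontinuous on compact subsets of $E\times\R^q$.
\end{assumption}

By equicontinuity, after enlarging $\varpi_K$, the inequality for $\cB_\theta$ in Theorem \ref{th:main}(b) also holds for $\alpha\in[0,1]$.

\begin{assumption}\label{as:coef}
Uniformly in $\theta$, the coefficients $b_\theta$ and $\Sigma_\theta$ are Lipschitz and bounded at the origin, $\cH_\theta$ is convex and locally bounded, and $\cI_\theta$ is bounded and uniformly continuous.
\end{assumption}

\begin{remark}
Theorem \ref{th:main} contains the strict comparison principle of \cite[Theorem 3.1]{DFKN} when the point penalizations there are quadratic near their centre, as they are in both collections used in that paper.

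A controlled growth coupling satisfies $\widehat A_\theta(\frac\alpha2d^2)\le\varpi_K(\alpha d^2+d)$ for $\alpha>1$. Taking $\alpha=t/d^2$ with $t>0$ small and fixed gives $\Gamma_{A_\theta}d^2\le Cd^2$ near the diagonal. This is Osgood growth with $\rho_n(r)=r^2$ and $\omega(t)=Ct$. Their compatibility assumption bounds $A_\theta$ on the penalizations and makes $\cB_\theta(x,p)$ jointly continuous. Together with the maximum principle, this gives Assumption \ref{as:reg}. Finally, their sub- and supersolutions satisfy the viscosity inequalities used in our proof, by \cite[Lemmas 6.1 and D.1]{DFKN}.
\end{remark}

\section{Application to partial integro-differential operators}\label{sec:appl}

In this section we prove Theorem \ref{th:range}(a). Put
\[
\beta=\sigma/2,\qquad\phi_\delta(r)=(\delta^2+r^2)^{\beta/2},\qquad\omega_0(t)=t\big(1+\log^+(1/t)\big).
\]
Then $\phi_\delta$ is a gauge along any sequence $\delta\downarrow0$, and $C\omega_0$ is an Osgood function for $C\ge1$.

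\subsection{Integral operators}

\begin{proposition}\label{prop:jump}
Assume \eqref{eq:range} and let $\{a_\theta\}$ be of class $\cK_\gamma$. There is a constant $C$ such that, for all $\theta$, all $\delta\in(0,\frac12]$ and $r=|x-y|\le\frac12$,
\[
\Gamma_{J_\theta}(\phi_\delta\circ d)(x,y)\le C\omega_0(\phi_\delta(r))+C\delta^{1-\sigma/2}.
\]
\end{proposition}

\begin{proof}
After lowering $\gamma$, we may assume that $\gamma=\sigma<3/2$ or that $\sigma=3/2<\gamma\le2$. We drop the index $\theta$ and write $\phi=\phi_\delta$ and $R=(\delta^2+r^2)^{1/2}\le1$. Note that $\omega_0(\phi(r))\asymp R^\beta(1+\log(1/R))$.

Let $f\ominus g-\phi\circ d$ be maximal at $(x,y)$. Then $\nabla f(x)=\nabla g(y)=:p$, and $|p|\le R^{\beta-1}$. Set
\[
F(z)=f(x+z)-f(x)-\chi(z)\ip pz,\qquad G(z)=g(y+z)-g(y)-\chi(z)\ip pz.
\]
By maximality, for all $z,z'$,
\begin{equation}\label{eq:FG}
F(z)-G(z')\le\phi(|x-y+z-z'|)-\phi(r)-\ip{p}{\chi(z)z-\chi(z')z'}.
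\end{equation}
In particular $F\le G$.

\smallskip
{\bfseries Unmatched jumps:}
By concavity of $t\mapsto t^\beta$, we have $\phi(|x-y+z|)-\phi(r)\le\min\{|z|^\beta,R^{\beta-1}|z|\}$. By concavity of $t\mapsto t^{\beta/2}$, the same increment is at most $\ip pz+R^{\beta-2}|z|^2$. Taking $z'=0$ or $z=0$ in \eqref{eq:FG} therefore gives $F\le D$ and $-G\le D$, where
\[
D(z)=\begin{cases}2R^{\beta-2}|z|\min\{|z|,R\}&\text{if }\chi(z)=1,\\ \min\{|z|^\beta,R^{\beta-1}|z|\}&\text{if }\chi(z)=0.\end{cases}
\]
With $m(z)=\min\{a(x,z),a(y,z)\}$, we obtain
\begin{equation}\label{eq:split}
Jf(x)-Jg(y)\le\int m\,(F-G)\dd\nu+\int|a(x,\cdot)-a(y,\cdot)|\,D\dd\nu .
\end{equation}
The first term is nonpositive. Since $\beta<\sigma$, integration in polar coordinates gives $\int D\dd\nu\le CR^{\beta-\sigma}$ if $\sigma\ne1$. For $\sigma=1$ there is an additional factor $1+\log(1/R)$.

If $\sigma\le1$, then $|a(x,z)-a(y,z)|\le Cr^\sigma$, and the claim follows. If $\sigma>1$ and $r\le8\delta$, the second term in \eqref{eq:split} is at most $CrR^{\beta-\sigma}\le C\delta^{1-\sigma/2}$. From now on let $\sigma>1$ and $r>8\delta$, so that $R\asymp r$.

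We use an inequality of Glaeser type \cite{Gl}. Nonnegativity and Taylor's formula give $0\le a-s|\nabla_xa|+Cs^\gamma$ for all $s>0$. Hence $|\nabla_xa|\le Ca^{1-1/\gamma}$, and
\[
|a(x,z)-a(y,z)|\le Cr\,m(z)^{1-1/\gamma}+Cr^\gamma .
\]
The region $|z|>1$ contributes at most $Cr$ to the second term in \eqref{eq:split}. That term is therefore at most
\begin{equation}\label{eq:loss}
Cr^\beta+Cr^{\beta-2}\int_{|z|\le1}m^{1-1/\gamma}\,T\dd\nu,\qquad T(z)=r|z|\ell(z),\quad\ell(z)=\min\{|z|,r\}.
\end{equation}

\smallskip
{\bfseries Matched jumps:}
Choose orthonormal coordinates whose first axis is parallel to $x-y$. Partition $\R^q\setminus\{0\}$ into the maximal dyadic cubes $Q$ with $\diam Q\le\frac12\min\{r,\dist(0,Q)\}$. By maximality, $\diam Q\asymp\ell(z)$ for $z\in Q$. Each of $|z|$, $\ell$ and $T$ is comparable to a constant on $Q$.

Let $S$ be the intersection of such a cube with a line parallel to $x-y$. Write $\mathrm dt$ for length on $S$, and put $\nu_S=|z|^{-q-\sigma}\mathrm dt$. Since $\beta\le3/4$ and $r>8\delta$,
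\[
\phi''(s)=\beta(\delta^2+s^2)^{\beta/2-2}\big(\delta^2-(1-\beta)s^2\big)\le-cr^{\beta-2}\qquad\text{for }s\in[r/2,3r/2].
\]
For $z,z'\in S$, add \eqref{eq:FG} to the same inequality with $z$ and $z'$ exchanged. The compensators cancel, and with $s=|z-z'|\le r/2$ we get
\[
(F-G)(z)+(F-G)(z')\le\phi(r+s)+\phi(r-s)-2\phi(r)\le-cr^{\beta-2}|z-z'|^2.
\]
Integrate both variables against the finite measure $m\nu_S$. This corresponds to choosing the two jumps independently within $S$, and it yields
\begin{equation}\label{eq:gain}
\int_Sm\,(F-G)\dd\nu_S\le-cr^{\beta-2}\int_Sm\,\tau^2\dd\nu_S .
\end{equation}
Here $\tau(z)$ is the distance from $z$ to the barycentre of $m\nu_S$, or to any point of $S$ if that measure vanishes.

\smallskip
{\bfseries Balance:}
Young's inequality and the boundedness of $m$ give, pointwise,
\[
Cm^{1-1/\gamma}T-c\,m\tau^2\le C'\min\{T,\,T^\gamma\tau^{2-2\gamma}\}.
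\]
The average of this minimum over $S$ is at most $CT^\sigma\ell^{2-2\sigma}$. For $\gamma=\sigma<3/2$, this holds because $\tau^{2-2\gamma}$ is integrable at zero. For $\sigma=3/2<\gamma$, it holds because
\[
\int_0^\infty\min\{T,T^\gamma\tau^{2-2\gamma}\}\dd\tau=CT^{3/2}.
\]
Now $T^\sigma\ell^{2-2\sigma}=r^\sigma|z|^\sigma\ell^{2-\sigma}$. We combine \eqref{eq:loss} and \eqref{eq:gain} on each segment, and integrate over the segments of all cubes that meet the unit ball. On the other cubes we use $F\le G$. Then \eqref{eq:split} becomes
\[
Jf(x)-Jg(y)\le Cr^\beta+Cr^{\beta-2+\sigma}\int_0^2\min\{s,r\}^{2-\sigma}\frac{\mathrm ds}s\le Cr^\beta\big(1+\log(1/r)\big).\qedhere
\]
\end{proof}

\subsection{Drift, diffusion and Lyapunov control}

\begin{proof}[Proof of Theorem \ref{th:range}(a)]
Let $A_\theta=A^0_\theta+J_\theta$, where $A^0_\theta$ is the diffusion part, and let $\cB_\theta(x,p)=\ip{b_\theta(x)}p+\cH_\theta(p)$. Assumption \ref{as:reg} and hypothesis (b) of Theorem \ref{th:main} follow directly from Assumption \ref{as:coef}.

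At a maximum of $f\ominus g-d^2$, take second derivatives along the columns of the stacked matrix $\binom{\Sigma_\theta(x)}{\Sigma_\theta(y)}$. This synchronous coupling gives $\Gamma_{A^0_\theta}d^2\le Cd^2$. Lemma \ref{lem:chain} with $\Upsilon(t)=(\delta^2+t)^{\beta/2}$ then gives $\Gamma_{A^0_\theta}(\phi_\delta\circ d)\le C\phi_\delta\circ d$. Adding the bound of Proposition \ref{prop:jump} proves Osgood growth.

Finally, $V=\log(1+|x|^2/2)$ satisfies
\[
(1+|x|)|\nabla V|+(1+|x|^2)|D^2V|\le C,\qquad|V(x+z)-V(x)|\le C\log(1+|z|).
\]
Hence $H_\theta V$ is bounded uniformly in $\theta$.
\end{proof}

\section{Construction of test functions}\label{sec:test}

We need a version of the test function construction in \cite[Section 5]{DFKN} for arbitrary smooth penalizations. The method is theirs and that of \cite{CIL,BI}: convolve, perturb, and insert a smooth function. It rests on two classical facts about a semi-convex function $\varphi$.
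\begin{itemize}
\item (Alexandrov, \cite[Theorem A.2]{CIL}.) The function $\varphi$ is twice differentiable almost everywhere.
\item (Jensen, \cite[Lemma A.3]{CIL} and its proof.) Suppose that the maximum of $\varphi$ over a closed ball is attained only at the centre, and let $\delta>0$. Then the points at which $\varphi-\ip p\cdot$ attains its maximum over the ball, for some $|p|\le\delta$, form a set of positive measure.
\end{itemize}

\begin{proposition}\label{prop:test}
Let $U$ and $-W$ be real-valued functions with compact superlevel sets. Let $\Phi$ be smooth with $\|\Phi\|_{C^3}<\infty$, and let $(\bar x,\bar y)$ maximize $U\ominus W-\Phi$. For every $\tau>0$ there are $x,y\in E$ and $f,g,\tilde f,\tilde g\in C_c^\infty$ such that:
\begin{enumerate}[(a)]
\item $|x-\bar x|+|y-\bar y|<\tau$ and $U(x)-W(y)>U(\bar x)-W(\bar y)-\tau$;
\item $U-f$ has a strong maximum at $x$, and $W-g$ has a strong minimum at $y$;
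\item $\tilde f\ominus\tilde g-\Phi$ is maximal at $(x,y)$, and $\|f-\tilde f\|_{C^2}+\|g-\tilde g\|_{C^2}<\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\xi\in C_c^\infty$ with $\xi(z)=|z|^2$ on the unit ball and $\xi\ge1$ outside it. Fix a smooth, compactly supported vector field $\zeta$ with $\zeta(z)=z$ on the unit ball. Write $\xi_a=\xi(\cdot-a)$ and $\zeta_a=\zeta(\cdot-a)$. Let $\delta>0$ be small and let $\alpha$ be large.

\smallskip
{\bfseries Convolution:}
Let $\mu=\max(U\ominus W-\Phi)$. Put $U_0=\max\{U,-M\}$ and $W_0=\min\{W,M\}$. We take $M$ so large that $-M-\inf W_0+\|\Phi\|$ and $\sup U_0-M+\|\Phi\|$ are both at most $\mu-1$. With $\Psi_0=\delta\,\xi_{\bar x}\oplus\xi_{\bar y}$, the function $U_0\ominus W_0-\Phi-\Psi_0$ has a strong maximum $\mu$ at $(\bar x,\bar y)$. Define
\[
U^\alpha(a)=\sup_x\Big\{U_0(x)-\frac\alpha2|x-a|^2\Big\},\qquad W_\alpha(b)=\inf_y\Big\{W_0(y)+\frac\alpha2|y-b|^2\Big\}.
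\]
The functions $U^\alpha$ and $-W_\alpha$ are semi-convex, and equal to $-M$ outside a compact set. Hence $\Lambda=U^\alpha\ominus W_\alpha-\Phi-\Psi_0$ attains its maximum at some $(a_0,b_0)$, and this maximum is at least $\mu$.

\smallskip
{\bfseries Perturbation:}
The function $\Lambda-\delta\,\xi_{a_0}\oplus\xi_{b_0}$ has a strong maximum at $(a_0,b_0)$. Subtract $\ip{p_1}{\zeta_{a_0}}\oplus\ip{p_2}{\zeta_{b_0}}$ from it. For small $p=(p_1,p_2)$, the global maximum lies in the unit ball around $(a_0,b_0)$, where the subtracted term is affine. By the two facts above, we can choose $|p|\le\min\{\delta,1/\alpha\}$ and a global maximizer $(a,b)$ such that $U^\alpha$ and $W_\alpha$ are twice differentiable at $a$ and $b$, respectively. Thus $(a,b)$ maximizes $U^\alpha\ominus W_\alpha-\Phi-\Psi_1$ for some smooth $\Psi_1$ with $\|\Psi_1\|_{C^2}\le C\delta$. Moreover, $\Lambda(a,b)\ge\mu-C/\alpha$.

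Let $x$ and $y$ be optimizers in the definitions of $U^\alpha(a)$ and $W_\alpha(b)$. Then $|x-a|+|y-b|\le C\alpha^{-1/2}$. As $\alpha\to\infty$, the pairs $(x,y)$ therefore form a maximizing sequence for $U_0\ominus W_0-\Phi-\Psi_0$. For large $\alpha$ it follows that $U_0(x)=U(x)$ and $W_0(y)=W(y)$, and that (a) holds.

\smallskip
{\bfseries Smoothing:}
There are $\hat f,\hat g\in C_c^\infty$ with
\[
U^\alpha+\delta\xi_a\le\hat f\le U^\alpha+3\delta\xi_a,\qquad W_\alpha-3\delta\xi_b\le\hat g\le W_\alpha-\delta\xi_b .
\]
To obtain $\hat f$, use the second-order Taylor polynomial of $U^\alpha+2\delta\xi_a$ near $a$ and a mollification of this function away from $a$, and glue them with a cut-off. The construction of $\hat g$ is the same.

Set $f=\hat f(\cdot-x+a)$ and $g=\hat g(\cdot-y+b)$. For every $x'$,
\[
U(x')\le U^\alpha(x'-x+a)+\frac\alpha2|x-a|^2\le f(x')-\delta\xi_x(x')+\frac\alpha2|x-a|^2,
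\]
with equality at $x'=x$. The analogous inequality holds for $W$ and $g$, which proves (b).

Furthermore, $(a,b)$ maximizes $\hat f\ominus\hat g-\Phi-\Psi_1-3\delta\,\xi_a\oplus\xi_b$. After translation, $(x,y)$ maximizes $f\ominus g-\Phi-\Psi$ for some $\Psi$ with
\[
\|\Psi\|_{C^2}\le C\delta+C\alpha^{-1/2}\|\Phi\|_{C^3}.
\]
Put
\[
f_1=\ip{\nabla_x\Psi(x,y)}{\zeta_x}+C\|\Psi\|_{C^2}\,\xi_x,\qquad g_1=\ip{\nabla_y\Psi(x,y)}{\zeta_y}+C\|\Psi\|_{C^2}\,\xi_y.
\]
If $C$ is large enough, depending only on $q$, $\xi$ and $\zeta$, then Taylor's formula shows that $\Psi-f_1\oplus g_1$ is maximal at $(x,y)$. So $\tilde f=f-f_1$ and $\tilde g=g+g_1$ satisfy (c), provided we first take $\delta$ small and then $\alpha$ large.
\end{proof}

\section{Proof of the strict comparison principle}\label{sec:proof}

\subsection{Comparison for coercive sub- and supersolutions}

\begin{proposition}\label{prop:core}
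Let $H$ be as in Theorem \ref{th:main}, let $U$ and $-W$ be real-valued functions with compact superlevel sets, and let $k_1,k_2\in C(E)$. Suppose that, for all $f\in C_c^\infty$, we have $U-\lambda Hf\le k_1$ at strong maxima of $U-f$, and $W-\lambda Hf\ge k_2$ at strong minima of $W-f$. Then there is $z\in E$ with
\[
\sup(U-W)=U(z)-W(z)\le k_1(z)-k_2(z).
\]
\end{proposition}

\begin{proof}
Let $M=\sup(U-W)$ and $L=\sup U-\inf W-M+2$. There is a compact set $K$ that contains $x$ and $y$ whenever $U(x)-W(y)\ge M-1$. Take $\rho_n,\omega,r_0,e_n$ for $K$ from Definition \ref{def:osgood}. Fix $0<\eta<\min\{r_0,\frac12\}$ and $0<t_0<\liminf_n\rho_n(\eta)$.

\smallskip
{\bfseries The penalization:}
The function $\eta/\omega$ is nonincreasing and not integrable at zero. By truncation and one-sided mollification, we find a smooth nonincreasing $\psi\ge0$ on $[0,\infty)$ such that
\[
\psi=0\ \text{ on }[t_0,\infty),\qquad\psi\,\omega\le\eta,\qquad\int_0^{t_0}\psi\ge L .
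\]
Let $\Upsilon(t)=\int_0^t\psi$. Choose $n$ so large that
\[
\rho_n(\eta)>t_0,\qquad\Upsilon(\rho_n(0))\le\eta,\qquad\psi(0)e_n\le\eta.
\]
The function $\Phi=\Upsilon\circ\rho_n\circ d$ is smooth and nonnegative. It depends only on $|x-y|$, and equals a constant not smaller than $L$ for $|x-y|\ge\eta$. By Lemma \ref{lem:chain},
\begin{equation}\label{eq:small}
\Gamma_{A_\theta}\Phi(x,y)\le2\eta\qquad\text{for }x,y\in K\text{ with }|x-y|\le\eta .
\end{equation}
Also, $\nabla_x\Phi=-\nabla_y\Phi=\alpha(x-y)$ with $\alpha=\alpha(x,y)\ge0$. Writing $r=|x-y|$, we have
\begin{equation}\label{eq:grad}
\alpha r^2=\psi(\rho_n(r))\,r\rho_n'(r)\le C\psi(\rho_n(r))\,\omega(\rho_n(r))\le C\eta ,
\end{equation}
where $C$ does not depend on $\eta$.

\smallskip
{\bfseries The difference of Hamiltonians:}
The function $U\ominus W-\Phi$ has a maximizer $(\bar x,\bar y)$, and the maximum is at least $M-\eta$. Hence $\Phi(\bar x,\bar y)<L$, so that $|\bar x-\bar y|<\eta$. Apply Proposition \ref{prop:test} with $\tau$ so small that
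\[
|x-y|<\eta\qquad\text{and}\qquad U(x)-W(y)\ge M-2\eta.
\]
Then $x,y\in K$. By \eqref{eq:small} and Assumption \ref{as:reg},
\[
A_\theta f(x)-A_\theta g(y)\le2\eta+C_K\tau .
\]
Next, $\nabla\tilde f(x)=\nabla\tilde g(y)=\alpha(x-y)$, and this vector is bounded independently of $\tau$. For small $\tau$, equicontinuity, hypothesis (b) and \eqref{eq:grad} give
\[
\cB_\theta(x,\nabla f(x))-\cB_\theta(y,\nabla g(y))\le\varpi_K(C\eta+\eta)+\eta .
\]
We take $\tau$ so small that also $C_K\tau\le\eta$. Then, for all $\theta$,
\[
H_\theta f(x)\le H_\theta g(y)+\kappa_\eta,\qquad\kappa_\eta=4\eta+\varpi_K(C\eta+\eta)+\varpi_K(\eta).
\]
Taking $\sup\inf$ on both sides gives $Hf(x)\le Hg(y)+\kappa_\eta$. The viscosity inequalities now yield
\[
M-2\eta\le U(x)-W(y)\le k_1(x)-k_2(y)+\lambda\kappa_\eta .
\]
Let $\eta\downarrow0$ along a sequence for which $x$ and $y$ converge to some $z\in K$. By semicontinuity, $U(z)-W(z)=M$, and the claim follows.
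\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
We use the convexity argument of \cite{DFKN}. Each $H_\theta$ is convex on $\cD$, and $H_\theta V\le c_V$. Therefore, for $f\in C_c^\infty$,
\[
H\big((1-\eps)f+\eps V\big)\le(1-\eps)Hf+\eps c_V,\qquad H\big((1+\eps)f-\eps V\big)\ge(1+\eps)Hf-\eps c_V.
\]
It follows that Proposition \ref{prop:core} applies to
\[
U=\frac{u-\eps V}{1-\eps},\quad W=\frac{v+\eps V}{1+\eps},\quad k_1=\frac{h_1-\eps V+\eps\lambda c_V}{1-\eps},\quad k_2=\frac{h_2+\eps V-\eps\lambda c_V}{1+\eps}.
\]
After multiplying by $1-\eps^2$, we obtain a maximizer $z$ of $Q=u-v+\eps(u+v-2V)$ with
\[
Q(z)\le h_1(z)-h_2(z)+\eps\big(\|h_1\|+\|h_2\|+2\lambda c_V\big).
\]
For $x\in K$, the inequality $Q(x)\le Q(z)$ implies both that $z\in\widehat K$ and that
\[
u(x)-v(x)\le Q(z)+\eps\big(\|u\|+\|v\|+2\textstyle\sup_KV\big).
\]
This proves \eqref{eq:strict}.\qed

\section{Failure of uniqueness}\label{sec:counter}

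In this section we prove Theorem \ref{th:range}(b). Since the classes $\cK_\gamma$ are nested, it suffices to treat three cases:
\[
\text{(I) }\max\{0,\sigma-1\}<\gamma<\sigma,\qquad\text{(II) }\sigma>\tfrac32,\ \gamma=\infty,\qquad\text{(III) }\sigma=\gamma=\tfrac32 .
\]
We work in dimension $q=1$ until the last step.

\subsection{The two functions}
Put
\[
N=\lceil3/\sigma\rceil\ge2,\qquad\ell_k=2^{-k},\qquad M_k=k^{-1/4},\qquad\eta_k=\tfrac18(M_k-M_{k+1})\asymp k^{-5/4}.
\]
The sequence $\eta_k$ is decreasing. For $k\ge k_0$, with $k_0$ large, let $I_k$ be the largest subinterval of $[k^{-N},k^{-N}+k^{-N-1}]$ with endpoints in $\ell_k\mathbb Z$, and let $s_k=\max I_k$. The length of $I_k$ and the gap between $I_k$ and $I_{k+1}$ are both comparable to $k^{-N-1}$.

Fix a smooth, odd, nondecreasing function $S$ with $S=1$ on $[\frac16,\infty)$. Define
\[
w(x)=M_k\,S\big(\sin(2\pi x/\ell_k)\big)+\eta_k\sin(2\pi x/\ell_k)\qquad\text{for }x\in I_k,
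\]
and $w=0$ outside these intervals. Let $G$ be even, continuous and nondecreasing in $|x|$, with $G=\frac34M_k$ on $I_k$ and $G$ constant for $|x|\ge s_{k_0}$. Then $G(0)=0$. Set
\[
u=w-G,\qquad v=w+G.
\]
Both functions are bounded and uniformly continuous, and vanish at $0$. On $[-s_k,s_k]$,
\begin{equation}\label{eq:bounds}
|w|\le M_k+\eta_k,\qquad|u|,|v|\le2M_k,\qquad\max\{u,-v\}\le\tfrac14M_k+\eta_k .
\end{equation}
Each of $u$ and $-v$ exceeds $M_k/4$ somewhere in $I_k$, and $M_k/s_k\to\infty$. Hence no differentiable function touches $u$ from above, or $v$ from below, at $0$.

\subsection{Separating operators}
All kernels below have finite $\nu$-mass and are supported in $|z|\le\frac12$. The operator \eqref{eq:jump} with such a kernel $a$ is
\[
Lf(x)=\int\big(f(x+z)-f(x)\big)a(x,z)\,\nu(\mathrm dz)-B(x)f'(x),\qquad B(x)=\int\chi(z)\,z\,a(x,z)\,\nu(\mathrm dz).
\]
We apply $L$ to $u$ or $v$ only at points where $B=0$ or the function is differentiable. If $f\in C^2$ and $u-f$ is maximal at such a point $x$, then $Lf(x)\ge Lu(x)$. The reverse inequality holds for $v$ at minima of $v-f$.

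We use two building blocks.
\begin{itemize}
\item \emph{Drift} (for $\sigma\ge1$). Let $b\in\R$. For a suitable $c_\sigma>0$, the kernel $c_\sigma|b|\one_{[1/4,1/2]}(-z\sgn b)$ has $B=-b$. Adding it to a kernel adds $bf'+O(|b|\|f\|)$ to $Lf$.
\item \emph{Common jump into $Z\subseteq[-R,R]$ at rate $\varrho$.} Take the kernel $\varrho|Z|^{-1}|z|^{1+\sigma}\one_Z(z)$. If $\sigma\ge1$, add the drift that makes $B=0$. The resulting kernel does not depend on $x$ and is bounded by $\varrho R^{1+\sigma}/|Z|+C\varrho R$. Its operator is
\[
Lf(x)=\frac\varrho{|Z|}\int_Z\big(f(x+z)-f(x)\big)\dd z+O(\varrho R\|f\|).
\]
\end{itemize}

\begin{proposition}\label{prop:sep}
In each of the cases (I)--(III) there are $r_*>0$, a constant $C$, and a family of kernels $\{a_{x,y}\}_{x,y\in P}$ of class $\cK_\gamma$, where $P=[-r_*,r_*]\setminus\{0\}$, whose operators $L=L_{x,y}$ satisfy
\begin{equation}\label{eq:sep}
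Lu(x)-Lv(y)\ge1,\qquad Lu(x)\ge-C,\qquad Lv(y)\le C .
\end{equation}
\end{proposition}

\begin{proof}
Define $k$ by $s_{k+1}<\max\{|x|,|y|\}\le s_k$. By taking $r_*$ small we may assume that $k$ is large. Constants do not depend on $x$ and $y$, and $o(1)$ refers to $r_*\to0$.

\smallskip
{\bfseries Case 1: $|x-y|>\ell_k/4$.}
Define $i$ by $\ell_i/8<|x-y|\le\ell_i/4$. Then $i<k$, and $i\to\infty$ as $r_*\to0$. Let $Z$ be the set of $z$ with $x+z,\,y+z\in I_i$ and
\[
\sin\big(2\pi(x+z)/\ell_i\big)\ge\tfrac16,\qquad\sin\big(2\pi(y+z)/\ell_i\big)\le-\tfrac16 .
\]
If $x>y$, both inequalities hold when $(x+z)/\ell_i\in[\frac1{32},\frac3{32}]$ modulo $1$. If $x<y$, they hold when $(x+z)/\ell_i\in[\frac{13}{32},\frac{15}{32}]$ modulo $1$. Hence $|Z|\ge ci^{-N-1}$, while $|z|\le Ci^{-N}$ on $Z$.

For $z\in Z$, both $u(x+z)$ and $-v(y+z)$ are at least $M_i/4$. By \eqref{eq:bounds},
\[
u(x+z)-u(x)\ge\tfrac14(M_i-M_{i+1})-\eta_{i+1}\ge\eta_i,
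\]
and likewise $v(y+z)-v(y)\le-\eta_i$. Use a common jump into $Z$ at rate $1/\eta_i$. Its kernel is bounded by $Ci^{9/4-N\sigma}+Ci^{5/4-N}=o(1)$. We get $Lu(x)\ge1-o(1)$ and $Lv(y)\le-1+o(1)$.

\smallskip
{\bfseries Case 2: $|x-y|\le\ell_k/4$ and $u(x)-v(y)\le-M_k/4$.}
Let $j=2^{20}k$, so that $M_j=M_k/32$, and let $Z=\{z:|x+z|\le\frac12j^{-N}\}$. For $z\in Z$, both $x+z$ and $y+z$ lie in $[-s_j,s_j]$. By \eqref{eq:bounds}, $u(x+z)-v(y+z)\ge-M_k/8$, and each of $u$ and $v$ changes by at most $3M_k$ under the jump.

Use a common jump into $Z$ at rate $16/M_k$. Here $R\asymp|Z|\asymp k^{-N}$, so the kernel is $o(1)$. We get $Lu(x)-Lv(y)\ge2-o(1)$ and $|Lu(x)|+|Lv(y)|\le C$.

\smallskip
{\bfseries Case 3: $|x-y|\le\ell_k/4$ and $u(x)-v(y)>-M_k/4$.}
Write $\ell=\ell_k$. Both $|x|$ and $|y|$ exceed $s_{k+2}$, so
\[
w(x)-w(y)>\tfrac32M_{k+2}-\tfrac14M_k=\big(\tfrac54-o(1)\big)M_k .
\]
By \eqref{eq:bounds}, $w(x)\ge M_k/8$ and $w(y)\le-M_k/8$. Since the gaps are longer than $\ell$, both points lie in the interior of $I_k$, where $u'=v'=w'$. As $|w'|\le CM_k/\ell$ there, we have $|x-y|\ge c\ell$.

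A zero of $\sin(2\pi\,\cdot/\ell)$ lies between $x$ and $y$, so one of the two points is within $\ell/8$ of it. At that point $|w'|\ge\eta_k/\ell$. Suppose that this point is $x$. We construct $L$ with $Lu(x)\to+\infty$ and $|Lv(y)|\le C$, which gives \eqref{eq:sep}. If the point is $y$, the same construction with the roles of the points and the signs reversed gives $Lv(y)\to-\infty$ and $|Lu(x)|\le C$.

\smallskip
\emph{Order $\sigma<1$.} We are in case (I). Let $\varphi\ge0$ be smooth and supported in $(-1,1)$, with $\varphi(0)=1$. Set
\[
a(x',z)=\ell^\gamma\varphi\Big(\frac{x'-x}{|x-y|}\Big)\one_{[\ell/32,\ell/16]}\big(z\sgn w'(x)\big).
\]
This is bounded in $\cC^\gamma$ and vanishes at $x'=y$, so $Lv(y)=0$. The jumps from $x$ stay within $3\ell/16$ of the zero and raise $u$ by at least $c\eta_k$. Hence $Lu(x)\ge c\eta_k\ell^{\gamma-\sigma}\to\infty$.

\smallskip
\emph{Order $\sigma\ge1$.} Let $n(z)$ be an integer nearest to $z/\ell$, and put $t(z)=|z/\ell-n(z)|$. We choose an exponent $m$, a set $Z\subseteq[\ell,\ell^{1/2}]$ and a function $\epsilon:Z\to[\ell,1]$ such that
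\begin{equation}\label{eq:res}
\int_Z\epsilon^m\,(z+t^2)\dd\nu\le C,\qquad\int_Z\epsilon^{m-1}z\dd\nu\ge ck^{4/3}.
\end{equation}
The choices are as follows.
\begin{enumerate}[(I)]
\item Take $m=\gamma$, $\epsilon=\ell$ and $Z=[\ell,\ell+\ell^{1+(\sigma-\gamma)/3}]$. Then $\nu(Z)\asymp\ell^{(\sigma-\gamma)/3-\sigma}$ and $z+t^2\le C\ell^{2(\sigma-\gamma)/3}$ on $Z$. The first integral is bounded, and the second is comparable to $\ell^{-2(\sigma-\gamma)/3}$.
\item Take $m=2$, $\epsilon=\ell^{(2\sigma-3)/4}$ and $Z=[\ell,\ell+\ell^{3/2}]$. Then $\nu(Z)\asymp\ell^{1/2-\sigma}$ and $z+t^2\le C\ell$ on $Z$. The first integral is bounded, and the second is comparable to $\ell^{-(2\sigma-3)/4}$.
\item Take $m=3/2$, $\epsilon=k^{-4/3}z/t^2$ and $Z=\{z\in[\ell^{3/4},\ell^{1/2}]:t(z)\ge\ell^{1/8}\}$. Then $z\le t^2$ on $Z$. Summing over the periods, we find
\[
\int_Z\frac{\mathrm dz}{z\,t(z)}\asymp\sum_{\ell^{-1/4}\le n\le\ell^{-1/2}}\frac1n\int_{\ell^{1/8}}^{1/2}\frac{\mathrm dt}t\asymp k^2 .
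\]
The two integrals in \eqref{eq:res} are comparable to this one multiplied by $k^{-2}$ and by $k^{-2/3}$, respectively.
\end{enumerate}

Since $|I_k|\gg\ell^{1/2}$, there is a sign $\varsigma$ such that $x+\varsigma Z$ and $y+\varsigma Z$ lie in $I_k$. Let $\varphi\ge0$ be a fixed smooth, compactly supported function equal to $1$ on $[-1,1]$. For a sign $\varsigma'$ to be chosen, put
\[
a(x',z)=\varphi(x')\,\big|\epsilon(|z|)+\varsigma'(x'-y)\big|^m\,\one_Z(\varsigma z),\qquad\widetilde B(x')=\int\ell\,n(z)\,a(x',z)\,\nu(\mathrm dz).
\]
These kernels form a family of class $\cK_\gamma$; in case (II), each is a quadratic polynomial in $x'$ times $\varphi$.

Because $|x-y|\le\epsilon/4$, we have $a(x,z)\asymp a(y,z)=\epsilon^m$ on $\varsigma Z$. There, the difference $a(x,z)-a(y,z)$ has the sign of $\varsigma'(x-y)$ and size comparable to $\epsilon^{m-1}|x-y|$. Also, $\ell n(z)$ has the sign of $z$ and size comparable to $|z|$. By \eqref{eq:res},
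\[
|\widetilde B(x)|+|\widetilde B(y)|\le C,\qquad|\widetilde B(x)-\widetilde B(y)|\ge c\,\ell k^{4/3}.
\]
We choose $\varsigma'$ so that $\widetilde B(y)-\widetilde B(x)$ has the sign of $u'(x)$.

On $I_k$, the function $u$ agrees with a smooth $\ell$-periodic function whose second derivative is $O(\ell^{-2})$. For $z\in\varsigma Z$, this gives
\[
u(x+z)-u(x)-zu'(x)=-\ell\,n(z)\,u'(x)+O(t(z)^2),
\]
and the same holds for $v$ at $y$. By \eqref{eq:res}, the operator with kernel $a$ therefore takes the value $-\widetilde B(x)u'(x)+O(1)$ on $u$ at $x$, and the value $-\widetilde B(y)v'(y)+O(1)$ on $v$ at $y$. Add the bounded drift $b=\widetilde B(y)$. Then $Lv(y)=O(1)$, and
\[
Lu(x)=\big(\widetilde B(y)-\widetilde B(x)\big)u'(x)+O(1)\ge c\,k^{4/3}\eta_k-C\longrightarrow\infty ,
\]
because $\eta_k\asymp k^{-5/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:range}(b)}
Decrease $r_*$ so that $u(x)-v(y)\le\frac12$ for $x,y\in P$, and let $\kappa=\min\{\frac12,2G(r_*)\}>0$. By \eqref{eq:sep}, there are uniformly bounded constants $c_{x,y}$ with
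\[
L_{x,y}v(y)\le c_{x,y}\le L_{x,y}u(x)-1.
\]
Define
\[
H_0f=\sup_{x\in P}\inf_{y\in P}\big\{L_{x,y}f-c_{x,y}+v(y)\big\}.
\]
Let $f\in C^2$. If $u-f$ is maximal at $x\in P$, we choose this $x$ in the supremum and obtain
\begin{equation}\label{eq:sub}
H_0f(x)\ge\inf_{y\in P}\{1+v(y)\}\ge u(x)+\kappa .
\end{equation}
If $v-f$ is minimal at $y\in P$, we choose this $y$ in each infimum and obtain
\begin{equation}\label{eq:super}
H_0f(y)\le v(y).
\end{equation}

Now put $\bar u=\max\{u+\kappa,v\}$ and
\[
Hf=\max\big\{v,\min\{\bar u,H_0f\}\big\}.
\]
This Hamiltonian has the required form. It arises by adding one control for each player, with zero kernel and with cost $-v$ or $-\bar u$, respectively. All costs are uniformly bounded and have a common modulus of continuity.

We claim that both $v$ and $\bar u$ solve $f-Hf=0$. Since $v\le Hf\le\bar u$ for every $f$, the function $v$ is a subsolution and $\bar u$ is a supersolution. The two remaining inequalities are trivial at points where $\bar u=v$.

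At any other point we have $\kappa>2G$, so the point lies in $[-r_*,r_*]$, and $\bar u=u+\kappa$ there. If $\bar u-f$ is maximal at such a point, then so is $u-f$. The point is then not $0$, and \eqref{eq:sub} gives $Hf=\bar u$ there. If $v-f$ is minimal at such a point, then again the point is not $0$, and \eqref{eq:super} gives $Hf=v$ there. This proves the claim. The two solutions differ, because $\bar u(0)=\kappa>0=v(0)$.

For $q\ge2$, write $z=(z_1,z')$ and regard $u$, $v$ and the costs as functions of $x_1$. Replace each kernel $a$ by
\[
c_q^{-1}a(x_1,z_1)\one_{\{|z'|\le|z_1|\}},\qquad c_q=\int_{|z'|\le1}(1+|z'|^2)^{-(q+\sigma)/2}\dd z'.
\]
These kernels are of class $\cK_\gamma$, are supported in the unit ball, and are even in $z'$. The $z_1$-marginal of each new L\'evy measure is the old one. Hence \eqref{eq:sub} and \eqref{eq:super} hold for test functions on $\R^q$, and the rest of the argument is unchanged.\qed

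\end{document}
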